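\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\G{\Gamma}
\def\Om{\Omega}
\def\D{\mathcal{D}}
\def\U{\mathcal{U}}
\def\cP{\mathcal{P}}
\def\cW{\mathcal{W}}
\def\q{\mathfrak{q}}
\def\FP{{\rm FP}}
\def\Tor{{\rm Tor}}
\def\Ext{{\rm Ext}}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Measure equivalence of residually free groups]{Measure equivalence of
subgroups of direct products of limit groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finitely presented residually free groups up to measure
equivalence. Each such group determines a subdirect sum of real nilpotent Lie
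algebras. This sum, together with the triviality or non-triviality of the
centre, is a complete invariant.
\end{abstract}

\maketitle

\section{Introduction}

A finitely presented subgroup of a direct product of two free groups is
virtually a product of free groups \cite{BR}. Stallings' example \cite{St}
shows that this fails with three factors. The natural setting for the
resulting theory is the class of {\em limit groups}, that is, finitely
generated fully residually free groups: a finitely generated group is
residually free exactly when it embeds in a direct product of finitely many of
them \cite{KM,Se}.

Bridson, Howie, Miller and Short \cite{BHMS1} proved that a residually free
group of type $\FP_\infty(\Q)$ is virtually a direct product of limit groups.
They also found that nilpotent groups govern the difference between an
arbitrary finitely presented residually free group and a product, and they
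proposed the problem of understanding all such groups. Their structure theorem
can be stated as follows.

Let $\G_1,\dots,\G_n$ be finitely generated groups, $n\ge0$, and let
$\pi_i:\G_i\to Q_i$ be epimorphisms onto torsion-free nilpotent groups. Let
$Q<Q_1\times\dots\times Q_n$ be a subgroup that maps onto each $Q_i$,
intersects each $Q_i$ trivially, and has image of finite index in
$Q_i\times Q_j$ whenever $i\ne j$. We call
\begin{equation}\label{standard}
S=\Z^d\times(\pi_1\times\dots\times\pi_n)^{-1}(Q)
\end{equation}
a {\em standard group} over $\G_1,\dots,\G_n$. Every finitely presented
residually free group has a subgroup of finite index that is standard over
non-abelian limit groups \cite{BHMS1}. Conversely, all such standard groups are
finitely presented \cite[Theorem A]{BHMS2}. Taking the Lie algebras of the real
Malcev completions, we obtain
$$\q\subset\q_1\oplus\dots\oplus\q_n,$$
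which we call the {\em Lie datum}. Zero summands are retained, so $n$ is part
of the datum. An isomorphism of Lie data consists of a renumbering of the
summands and isomorphisms $\q_i\to\q_i'$ whose sum carries $\q$ onto $\q'$.

In this article we classify these groups up to Gromov's {\em measure
equivalence} \cite{Gr}, the relation modelled on that between two lattices in
one locally compact group. One would expect this relation to ignore the
nilpotent quotients, since all infinite amenable groups are measure equivalent
\cite{OW}. In fact it remembers their Lie algebras exactly, and it is the limit
groups that it forgets.

\begin{thmA}\label{main}
Two finitely presented residually free groups are measure equivalent if and
only if their Lie data are isomorphic and their centres are either both trivial
or both non-trivial.
\end{thmA}

For example, let $\chi:F_2\to\Z$ be an epimorphism. For each integer
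$\lambda\ge2$, consider the subgroup of $F_2^{\,4}$ on which
$\chi\times\chi\times\chi\times\chi$ takes values of the form
$(x,y,x+y,x+\lambda y)$. No two of these groups are measure equivalent: they
are distinguished by the cross-ratio of four lines in the plane $\q$.

The first corollary characterises the groups of \cite[Corollary 1.1]{BHMS1}
in terms of ergodic theory.

\begin{corollary}\label{c:products}
A finitely presented residually free group is measure equivalent to a direct
product of finitely many free groups of finite rank if and only if it is of
type $\FP_\infty(\Q)$.
\end{corollary}

Finiteness properties are not preserved by measure equivalence in general.
But Theorem \ref{main}, with results of Kochloukova \cite{Ko} and of Cohen and
Shusterman \cite{CS}, gives:

\begin{corollary}\label{c:finiteness}
Among finitely presented residually free groups, each of the properties
${\rm F}_k$ and $\FP_k(\Q)$ is an invariant of measure equivalence.
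\end{corollary}

The classification contains that of the nilpotent Lie groups that admit
lattices.

\begin{corollary}\label{c:nilpotent}
To each finitely generated torsion-free nilpotent group $N$ one can associate a
finitely presented subgroup $S_N$ of a direct product of free groups, so that
$S_N$ and $S_{N'}$ are measure equivalent if and only if $N$ and $N'$ have
isomorphic real Malcev completions.
\end{corollary}

Theorem \ref{main} has two halves, with independent proofs. The first holds for
a much wider class of factors.

\begin{thmA}\label{rigid}
Let $S$ and $S'$ be standard groups over torsion-free acylindrically hyperbolic
groups. If $S$ and $S'$ are measure equivalent, then their Lie data are
isomorphic, and $d=0$ if and only if $d'=0$.
\end{thmA}

\begin{thmA}\label{flexible}
Let $S$ and $S'$ be standard groups over non-abelian limit groups, with
$d=d'=0$. If their Lie data are isomorphic, then they are measure equivalent.
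\end{thmA}

The closest precedent for Theorem \ref{rigid} is the work of Monod and Shalom
\cite{MS} on direct products, which is the case $\q=0$. We use their method to
match up the factors. The main new step is a rigidity theorem for cocycles with
values in nilpotent Lie groups, which needs no integrability hypothesis. It
rests on an analogue of the commutator lemma of \cite{BM} and
\cite[Lemma 6.1]{BHMS1}, with iterated differences in place of iterated
commutators.

For Theorem \ref{flexible} we must compare a limit group with a free group
while keeping track of a map to a nilpotent group. Even with no map to track,
this comparison is a question raised by Gaboriau \cite{Ga05}. The case of
elementarily free groups was settled by Bridson, Tweedale and Wilton
\cite{BTW}, and their result was strengthened in \cite{CGMT}. We prove the
relative statement that we need, for all limit groups, in Section
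\ref{s:trees}. That section draws on ideas of Jaikin-Zapirain \cite{JZ},
Kielak \cite{Ki} and Fisher \cite{Fi}.

\section{Limit groups and couplings}

\subsection{Limit groups}\label{ss:limit}
We need the following properties of a limit group $\G$.
\begin{enumerate}
\item $\G$ is torsion-free and has a finite classifying space. Its finitely
generated subgroups are limit groups. Centralisers of non-trivial elements are
abelian and malnormal.
\item $\G$ embeds in an {\em iterated extension of centralisers} \cite{KM}.
This is a limit group obtained from a free group by finitely many steps
$E\mapsto E*_C(C\times\Z)$, with $C$ maximal abelian in $E$.
\item If $\G$ is non-abelian, it has a non-elementary acylindrical action on a
tree. Each non-trivial normal subgroup contains a hyperbolic element
\cite[\S\S2,3]{BHMS1}, and such an element has cyclic centraliser.
\item A subgroup of the form $F_k\rtimes\Z$, with $1\le k<\infty$, is
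isomorphic to $\Z^2$. This follows from \cite[Theorem 4.1]{BHMS1}.
\item $\G$ is free-by-(torsion-free nilpotent) \cite{Ko}.
\item $\G$ is RFRS in the sense of Agol. Indeed, start from $\G$ and repeatedly
replace a group $H$ by the kernel of
$H\to(H_1(H)/\text{torsion})\otimes\Z/2$. This series is functorial and has
trivial intersection in free groups, hence also in $\G$.
\end{enumerate}

\subsection{Couplings}
All maps between measure spaces are measurable, and null sets are ignored. A
{\em coupling} of countable groups $S$ and $S'$ is a non-zero standard
$\sigma$-finite measure space $\Sigma$ with commuting measure-preserving
actions of $S$ on the left and $S'$ on the right, each free and with a
fundamental domain of finite measure. The groups are {\em measure equivalent}
if a coupling exists, and it can then be taken ergodic. This is an equivalence
relation. It respects direct products, and a group is equivalent to its
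subgroups of finite index. See \cite{Fu}.

\subsection{Treeings}\label{ss:treeings}
Let $R$ be a measure-preserving equivalence relation with countable classes.
Its full group is denoted $[R]$. We shall use {\em Hopf's principle}: if two
sets of finite measure meet each $R$-invariant set in equal measure, then there
is a bijection between them whose graph lies in $R$.

Suppose that the underlying space has measure 1. A {\em treeing} of $R$ is a
countable family of partial bijections that makes each class into a tree. Its
{\em cost} is the sum of the measures of their domains, and depends only on $R$
\cite{Ga00}. If $R_0$ is generated by part of a treeing, we may move the
endpoints of the remaining edges within their $R_0$-classes and still have a
treeing of $R$. We call this {\em sliding}. We also use the following results.
\begin{enumerate}
\item The orbit relation of a free action of an infinite amenable group is
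generated by one transformation \cite{OW}. An aperiodic transformation is orbit
equivalent to the product of an identity map and a Bernoulli shift \cite{Dye}.
\item If a free action of a non-amenable group $\G$ has a treeing of cost $c$,
then $b_1^{(2)}(\G)=c-1>0$ and the other $\ell^2$-Betti numbers vanish
\cite{Ga00,Ga02}.
\item An ergodic relation with a treeing of integer cost $k\ge1$ is generated
by a free action of $F_k$ (Hjorth \cite{Hj}). By measurable selection, the same
is true of a treed relation all of whose ergodic components have cost $k$.
\end{enumerate}

\subsection{Notation}
For a standard group (\ref{standard}), let $p_i:S\to\G_i$ be the projection and
put
$$K_i=\ker p_i,\qquad L_i=S\cap\G_i=\ker\pi_i,\qquad
N_i=K_i\times L_i=\ker(S\to Q_i).$$
Then $\bigcap K_i=\Z^d$, and $N_iN_j$ has finite index in $S$ if $i\ne j$. The
real Malcev completions of $Q$ and $Q_i$ are denoted $G$ and $G_i$. The
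subgroup $G<G_1\times\dots\times G_n$ maps onto each $G_i$. Also
$G\cap G_i=1$, because $Q\cap Q_i$ is a lattice in this connected group. Primes
indicate the corresponding objects for $S'$.

\section{Reduction to standard groups}

\begin{prop}\label{reduce}
Theorems \ref{rigid} and \ref{flexible} imply Theorem \ref{main}.
\end{prop}

\begin{proof}
We first recall how standard subgroups arise. By
\cite[Proposition 3.1 and \S9]{BHMS1}, a finitely presented residually free
group is virtually $\Z^d\times S_1$, where $S_1$ is a finitely presented
subdirect product of non-abelian limit groups $\G_i$ and each
$L_i=S_1\cap\G_i$ is non-trivial. Here $d$ is the rank of the centre. By
\cite[Theorem 4.2]{BHMS1} we may assume that $S_1$ has image of finite index in
each $\G_i\times\G_j$ and that each $\G_i/L_i$ is virtually nilpotent. Pass to
the preimage in $S_1$ of torsion-free nilpotent subgroups of finite index in
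the $\G_i/L_i$, and replace the $\G_i$ by its projections. The result is
standard.

Theorem \ref{rigid} shows that the Lie datum does not depend on the choices
made, and that the conditions in Theorem \ref{main} are necessary. They are
sufficient by Theorem \ref{flexible}, since $\Z^d$ is measure equivalent to
$\Z$ for $d\ge1$.
\end{proof}

\section{The elements of the proofs}

Let $\Sigma$ be an ergodic coupling of groups $S$ and $S'$ as in Theorem
\ref{rigid}. In Section \ref{s:factors} we show that $\Sigma$ respects the
projections to the factors.

\begin{theorem}\label{factors}
We have $n=n'$, and $d=0$ if and only if $d'=0$. After renumbering, there are
for each $i$ a $K_i$-invariant $S'$-equivariant map $\Sigma\to\G_i'$ and a
$K_i'$-invariant $S$-equivariant map $\Sigma\to\G_i$.
\end{theorem}

In Section \ref{s:nilpotent} we push these maps into the Lie groups $G_i'$ and
correct them, one central layer at a time, until they are equivariant on both
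sides. This proves the next result, and with it Theorem \ref{rigid}.

\begin{theorem}\label{lie}
There are isomorphisms of Lie groups $\rho_i:G_i\to G_i'$ whose product carries
$G$ onto $G'$.
\end{theorem}

For Theorem \ref{flexible} we need two definitions. Let $k$ be a positive
integer. An epimorphism $\pi:\G\to Q$ is {\em $k$-treed} if $\G$ has a free
ergodic probability-preserving action with a treeing of cost $k+1$, one of
whose members is the transformation given by an element $w\in\ker\pi$ of
infinite order. Epimorphisms $\pi:\G\to Q$ and $\pi':\G'\to Q$ are
{\em coupled} if there are a coupling $\Sigma$ of $\G$ and $\G'$ and a map
$\psi:\Sigma\to Q$ with
$\psi(\gamma\omega\gamma')=\pi(\gamma)\psi(\omega)\pi'(\gamma')$.

\begin{theorem}\label{treed}
Every epimorphism from a non-abelian limit group $\G$ to a torsion-free
nilpotent group is $k$-treed, where $k=-\chi(\G)$.
\end{theorem}

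\begin{theorem}\label{coupled}
Let $\pi:\G\to Q$ be $k$-treed, let $q_1,\dots,q_r$ generate $Q$, and let
$m>r$. Then $\pi$ is coupled to the epimorphism $F_{mk+1}\to Q$ that sends a
basis to $(q_1,\dots,q_r,1,\dots,1)$.
\end{theorem}

These are proved in Sections \ref{s:trees} and \ref{s:free}. They allow us to
change the factors $\G_i$ while keeping $Q$ fixed. In Section \ref{s:complete}
we choose factors for which it is easy to change the lattice $Q<G$.

\section{Recognising the factors}\label{s:factors}

Write $X=\Sigma/S'$, normalised to have measure 1. The action of $S$ on $X$ is
ergodic. The image of $\omega\in\Sigma$ in $X$ is denoted $x$.

\begin{lemma}\label{sections}
Let $\Delta=S'/K'$ be a torsion-free quotient of $S'$ and let $N$ be normal in
$S$. There is an $N$-invariant $S'$-equivariant map $\Sigma\to\Delta$ if and
only if $N$ fixes a non-zero vector in $L^2(\Sigma/K')$. If two normal
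subgroups have this property, then so does their product.
\end{lemma}

\begin{proof}
Such a map amounts to an $N$-invariant section of the principal $\Delta$-bundle
$\Sigma/K'\to X$, and the indicator function of the section is a fixed vector.
Conversely, let $v\ne0$ be fixed. On each fibre where $v$ is not identically
zero, $|v|$ attains its maximum on a finite set. As $\Delta$ acts freely on its
non-empty finite subsets, one can select a point from each such subset in a way
that commutes with left translation. This gives an $N$-invariant section over
an $N$-invariant set of positive measure. Its $S$-translates are also
$N$-invariant, and by ergodicity they can be patched to a section over $X$.

Finally, let $v$ and $\tilde v$ be the indicator functions of sections
invariant under normal subgroups $N$ and $\tilde N$. Some right translate of
$\tilde v$ is not orthogonal to $v$, so $v$ has non-zero projection to the
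space of $\tilde N$-fixed vectors. This projection commutes with $S$, so the
image of $v$ is fixed by $N\tilde N$.
\end{proof}

We use the following facts about the bounded cohomology of countable groups
with coefficients in separable unitary representations; see
\cite[\S8.6, Chapter 12]{Mo} and \cite[\S\S3,4]{MS}. In degree 2, the following
maps are injective: inflation from a quotient, restriction to a normal subgroup
with amenable quotient, and induction through a coupling. There is also the
product formula of Burger and Monod,
$$H^2_b(A\times B,\mathcal H)\cong
H^2_b(A,\mathcal H^B)\oplus H^2_b(B,\mathcal H^A).$$
If $\G$ is acylindrically hyperbolic then $H^2_b(\G,\ell^2\G)\ne0$ \cite{HO}.

\begin{proof}[Proof of Theorem \ref{factors}]
Fix $j\le n'$. By inflation and induction,
$H^2_b(S,L^2(\Sigma/K_j'))\neq0$. This representation is a finite sum of
subrepresentations on each of which every $L_i$ acts either trivially or
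without non-zero fixed vectors. Choose a summand $\mathcal H$ with
$H^2_b(S,\mathcal H)\ne0$.

Suppose that $L=L_1\times\dots\times L_n$ acts trivially on $\mathcal H$. Lemma
\ref{sections} gives an $L$-invariant equivariant map $\psi:\Sigma\to\G_j'$.
The cocycle $\beta(s,x)=\psi(s\omega)\psi(\omega)^{-1}$ descends to the action
of the amenable group $S/L$ on the space of $L$-ergodic components. So for any
compact metrisable $\G_j'$-space $Y$ there is a map $\nu:X\to{\rm Prob}(Y)$
with $\nu(sx)=\beta(s,x)\nu(x)$. The map
$\omega\mapsto\psi(\omega)^{-1}\nu(x)$ is $S$-invariant, and its average over
$S\backslash\Sigma$ is a $\G_j'$-invariant probability measure on $Y$. Thus
$\G_j'$ is amenable, which is false.

Hence $\mathcal H^{L_i}=0$ for some $i=\sigma(j)$. Restricting to
$K_i\times L_i$ and applying the product formula, we get
$\mathcal H^{K_i}\ne0$. So there is a $K_{\sigma(j)}$-invariant
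$S'$-equivariant map $\psi_j:\Sigma\to\G_j'$. By symmetry, for each $i\le n$
there are an index $\tau(i)$ and a $K'_{\tau(i)}$-invariant $S$-equivariant map
$\varphi_i:\Sigma\to\G_i$.

Choose a set $A$ of positive measure, inside a fundamental domain for $S'$, on
which all these maps are constant. Given $s'\in S'$, Poincar\'e recurrence in
$S\backslash\Sigma$ provides $\omega\in A$, $s\in S$ and $m\ge1$ with
$s\omega s'^{\,m}\in A$. If $s'\in K'_{\tau\sigma(j)}$, then applying
$\varphi_{\sigma(j)}$ shows that $s\in K_{\sigma(j)}$, and applying $\psi_j$
then shows that $p_j'(s')^m=1$. Therefore $K'_{\tau\sigma(j)}\subset K'_j$.
Since $L_j'$ is non-trivial and lies in $K_l'$ for all $l\ne j$, we have
$\tau\sigma(j)=j$. By symmetry $\sigma$ and $\tau$ are inverse bijections.

If $1\ne s'\in\bigcap K_j'$, the same argument gives $s\in\bigcap K_i$, and
$s\ne1$ by the choice of $A$. So $d'>0$ implies $d>0$, and vice versa.
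\end{proof}

\section{Recognising the nilpotent quotients}\label{s:nilpotent}

A family $\Phi$ of real functions on a probability space $(X,\mu)$ is
{\em tight} if $\sup_{f\in\Phi}\mu(|f|>R)\to0$ as $R\to\infty$. It is
{\em tight modulo constants} if it becomes tight when a suitable constant is
subtracted from each member. A real cocycle $c$ of an ergodic
probability-preserving action is a coboundary if the functions $c(h,\cdot)$
form a tight family (Moore and Schmidt \cite{MoS}).

Put $\Delta_hf=f\circ h-f$. Eliminating unknown functions by repeated
differencing is a classical device, familiar in ergodic theory from \cite{HK}.
The next lemma says that, as regards tightness, differencing loses only
constants.

\begin{lemma}\label{differences}
Let $H$ act ergodically on $(X,\mu)$, preserving $\mu$. Let $f$ range over a
family $\Phi$ and let $g,h$ range over $H$.
\begin{enumerate}
\item If $\{\Delta_hf\}$ is tight, then $\Phi$ is tight modulo constants.
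\item If $\{\Delta_g\Delta_hf\}$ is tight, then so is $\{\Delta_hf\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the mean ergodic theorem, if $O\subset\R^2$ is a finite union of
rectangles then
$$(\mu\times\mu)\{(x,y):(f(x),f(y))\in O\}\le
\sup_h\mu\{x:(f(hx),f(x))\in O\}.$$
Taking increasing unions, the same holds for $O=\{(a,b):|a-b|>R\}$. So if $c$
is a median of $f$, then $\mu(|f-c|>R)\le2\sup_h\mu(|\Delta_hf|>R)$.

(2) By (1) there are constants $c_f(h)$ such that $\{\Delta_hf-c_f(h)\}$ is
tight. Choose $R$ with $\mu(|\Delta_hf-c_f(h)|>R)<1/4$ for all $f$ and $h$.
From $\Delta_{gh}f=(\Delta_gf)\circ h+\Delta_hf$ we get
$$|c_f(gh)-c_f(g)-c_f(h)|\le3R,$$
and hence $|c_f(h^m)-mc_f(h)|\le3Rm$. For a single $f$ the family
$\{\Delta_hf\}$ is tight, so $c_f$ is bounded. Letting $m\to\infty$ gives
$|c_f(h)|\le3R$, a bound independent of $f$ and $h$.
\end{proof}

\begin{prop}\label{sum}
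Let $S$ act ergodically on $(X,\mu)$, preserving $\mu$. Let $N_1,\dots,N_n$,
$n\ge2$, be normal subgroups such that $S_0=\bigcap_{i\ne j}N_iN_j$ has finite
index, and let $X_0\subset X$ be an ergodic component of $S_0$. Consider a
family of tuples $(f_1,\dots,f_n)$ in which $f_i$ is $N_i$-invariant. If the
sums $f_1+\dots+f_n$ are tight modulo constants, then so are the functions
$f_i|_{X_0}$.
\end{prop}

\begin{proof}
We treat $i=1$. Every $\Delta_s$ preserves $N_j$-invariance. So if
$k_j\in N_j$, the operator $\Delta_{k_2}\cdots\Delta_{k_n}$ kills
$f_2,\dots,f_n$ and the constants. It follows that the functions
$\Delta_{k_2}\cdots\Delta_{k_n}f_1$ form a tight family. For $h\in S_0$ and
$j\geq 2$, the operator $\Delta_h$ agrees on $N_1$-invariant functions with
some $\Delta_{k_j}$. Thus $\{\Delta_{h_2}\cdots\Delta_{h_n}f_1:h_j\in S_0\}$ is
tight. Restrict to $X_0$, apply Lemma \ref{differences}(2) $n-2$ times, and
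then apply Lemma \ref{differences}(1).
\end{proof}

\begin{lemma}\label{unipotent}
Let $H$ be a closed connected subgroup of a simply connected nilpotent Lie
group $P$. A probability measure on $P/H$ that is invariant under $g\in P$ is
carried by the fixed points of $g$.
\end{lemma}

\begin{proof}
By Chevalley's theorem, $H$ is the stabiliser of a vector in a unipotent
representation of $P$. For any vector $v$ the sequence $g^mv$ is polynomial in
$m$, so it is constant or tends to infinity. Now apply Poincar\'e recurrence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lie}]
If $n\le1$ all the Lie groups are trivial, so let $n\ge2$. Theorem
\ref{factors} gives $K_j$-invariant $S'$-equivariant maps $\Sigma\to Q_j'$.
Those with $j\ne i$ combine to give an $L_i$-invariant map to
$\prod_{j\ne i}Q_j'$. Since $Q'\cap Q_i'=1$, the group $Q'$ acts freely on this
product, which therefore maps equivariantly to $Q'$, and so to $Q_i'$. By the
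last assertion of Lemma \ref{sections}, there is an $N_i$-invariant
$S'$-equivariant map $\psi_i:\Sigma\to Q_i'\subset G_i'$.

In what follows we may replace $S$ by a subgroup $S_0$ of finite index, each
$N_i$ by $N_i\cap S_0$, the space $X$ by an ergodic component of $S_0$, and
$\Sigma$ by the preimage of that component. The image of $S$ in $G$ remains a
lattice, and the subgroups $N_iN_j$ still have finite index.

Put $P=\prod G_i'$. Consider products $M=\prod M_i$ of closed connected normal
subgroups $M_i<G_i'$ for which, after such a replacement, the following holds.
\begin{quote}
$(*)$ There are $N_i$-invariant $S'$-equivariant maps $\psi_i:\Sigma\to G_i'$
such that the cocycles $\beta_i(s,x)=\psi_i(s\omega)\psi_i(\omega)^{-1}$ are
independent of $x$ modulo $M_i$.
\end{quote}
This holds for $M=P$. Choose $M$ of least dimension, and write $\Psi=(\psi_i)$
and $\beta=(\beta_i)$. Modulo $M$, the cocycle $\beta$ is a homomorphism, and
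the map $X\to P/G'M$ induced by $\Psi$ is equivariant with respect to it. By
Lemma \ref{unipotent} this map is $S$-invariant, hence constant. Multiplying
$\Psi$ on the left by a constant, we may assume that it takes values in $G'M$.

We claim that $M=1$. If not, $G'$ is a proper connected subgroup of the
nilpotent group $G'M$, because $G'\cap G_i'=1$. So there is a non-zero
continuous homomorphism $\lambda:G'M\to\R$ that vanishes on $G'$. Put
$M_i^-=M_i\cap\ker\lambda$. Since $G'$ maps onto $G_i'$, we have
$[G_i',M_i]=[G',M_i]\subset M_i^-$. Thus $M_i^-$ is a closed connected normal
subgroup and $M_i/M_i^-$ is central in $G_i'/M_i^-$. Moreover $M_i^-\ne M_i$
for some $i$. We shall obtain a contradiction by proving $(*)$ for
$\prod M_i^-$.

Write $\beta_i(s,x)=r_i(s)m_i(s,x)$, where $r_i$ is a function on $S/N_i$ and
$m_i$ takes values in $M_i$. The function $f_i(s,x)=\lambda(m_i(s,x))$ is
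$N_i$-invariant in $x$. As $\lambda$ vanishes on $G'$, the formula
$b(x)=\lambda(\Psi(\omega))$ defines a function on $X$, and
$$f_1(s,x)+\dots+f_n(s,x)=b(sx)-b(x)-\lambda(r_1(s),\dots,r_n(s)).$$
As $s$ varies, the right side is tight modulo constants. By Proposition
\ref{sum}, after passing to finite index and absorbing constants into the
$r_i$, we may assume that each family $\{f_i(s,\cdot)\}$ is tight.

Fix $i$ with $M_i^-\ne M_i$. Work in $G_i'/M_i^-$, and identify $M_i/M_i^-$
with $\R$ by means of $\lambda$. The cocycle identity for $\beta_i$ reads
$$r_i(s)r_i(t)r_i(st)^{-1}=f_i(st,x)-f_i(s,tx)-f_i(t,x).$$
By tightness, the left side is a bounded real 2-cocycle on $S/N_i$. This group
is amenable, so we can alter $r_i$ by a bounded real function to make it a
homomorphism. Then $f_i$ is a tight cocycle for the action on the space of
$N_i$-ergodic components. Hence $f_i(s,x)=u_i(sx)-u_i(x)$ for an
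$N_i$-invariant function $u_i$. Lift $u_i$ to $M_i$ and replace
$\psi_i(\omega)$ by $u_i(x)^{-1}\psi_i(\omega)$. The new cocycle is $r_i(s)$
modulo $M_i^-$. This proves the claim.

Thus $\Psi$ takes values in $G'$, and each $\beta_i$ is a homomorphism on the
lattice $S/N_i<G_i$. By Malcev's theorem it extends to $\rho_i:G_i\to G_i'$,
and $\rho=\prod\rho_i$ maps $G$ into $G'$. Now $\Psi$ induces an
$S'$-equivariant map $S\backslash\Sigma\to\rho(G)\backslash G'$. By Lemma
\ref{unipotent}, a conjugate of the lattice $Q'$ lies in $\rho(G)$. Therefore
$\rho(G)=G'$, and each $\rho_i$ is onto. Exchanging the roles of the original
groups $S$ and $S'$ gives $\dim G_i=\dim G_i'$, so each $\rho_i$ is an
isomorphism.
\end{proof}

\section{Invariant random trees}\label{s:trees}

In this section we prove Theorem \ref{treed}. The tree will be an increasing
union of forests, each invariant under a subgroup of finite index. Throughout,
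$\G$ is a non-trivial limit group, and the notation is independent of that used
for standard groups.

\subsection{Affine sets}
For $H\le\G$, let $\D_H$ be the division closure of $\Q H$ in the algebra
$\U(H)$ of operators affiliated to the von Neumann algebra of $H$. It is a
division ring, since $H$ is locally indicable \cite{JL}, and it computes
$\ell^2$-Betti numbers. Put $\D=\D_\G$. We need two known facts.

\smallskip\noindent(D1) The multiplication maps from
$\D_H\otimes_{\Q H}\Q\G$ and $\Q\G\otimes_{\Q H}\D_H$ to $\D$ are injective,
and are bijective if $H$ has finite index. If $H$ is normal with torsion-free
nilpotent quotient, their image is an Ore domain with division ring of
fractions $\D$. The same holds with $\G$ replaced by a subgroup. See
\cite[Chapter 10]{Lu}.

\smallskip\noindent(D2) If a $\Q H$-module $J$ embeds in a $\D_H$-vector space,
then $\Tor_1^{\Q H}(\D_H,J)=0$. For free groups see \cite[\S2]{JZ}. In general,
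take a free normal subgroup $F<H$ as in \ref{ss:limit}(5). By Shapiro's lemma
and (D1), the module in question is an Ore localisation of
$\Tor_1^{\Q F}(\D_F,J)=0$.

\smallskip
An {\em affine $H$-space} is an affine space over a left $\D_H$-vector space,
with an action of $H$ such that $h(x+v)=hx+hv$. Each $h\ne1$ has exactly one
fixed point, namely
\begin{equation}\label{fixed}
p(h)=x+(1-h)^{-1}(hx-x),\qquad x\text{ arbitrary}.
\end{equation}
An {\em affine $H$-set} is a non-empty invariant subset of such a space. For a
set $\Om$, let $I_\Om$ be the kernel of the augmentation $\Q\Om\to\Q$. The next
lemma extends the $L^2$-subgroup rigidity of free groups \cite{JZ}, by a
different argument.

\begin{lemma}\label{affine}
If $\Om$ is an affine $H$-set, then $\Tor_1^{\Q H}(\D_H,I_\Om)=0$ and the map
$I_\Om\to\D_H\otimes_{\Q H}I_\Om$ is injective.
\end{lemma}

\begin{proof}
Extend scalars in the space of translations to obtain a free $\U(H)$-module
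$U$. The complex tensor power $\U(H)^{\otimes k}$ embeds in $\U(H^k)$, as one
sees by clearing denominators. So $U^{\otimes k}$, with the diagonal action of
$H$, embeds in a $\U(H^k)$-module. The latter is a $\D_H$-vector space by way
of the diagonal embedding $H\to H^k$.

Fix $o\in\Om$ and put $\mu_k(\sum a_xx)=\sum a_x(x-o)^{\otimes k}$. Let
$I^1=I_\Om$ and $I^{k+1}=I^k\cap\ker\mu_k$. On $I^k$ the map $\mu_k$ is
independent of $o$, hence equivariant. So $I^k/I^{k+1}$ embeds in a
$\D_H$-vector space. Also $\bigcap I^k=0$: given a finite subset of $\Om$,
apply a linear functional that is injective on it and use the Vandermonde
determinant.

Let $J\subset I_\Om$ be a finitely generated submodule, with the induced
filtration. By (D2), $\Tor_1$ vanishes on each $J/(J\cap I^k)$, and each
non-zero layer adds at least 1 to the dimension of
$\D_H\otimes J/(J\cap I^k)$. That dimension is bounded, so $J\cap I^k=0$ for
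large $k$. Thus $\Tor_1$ vanishes on $J$, and hence on $I_\Om$.

Now let $J$ be the kernel of $I_\Om\to\D_H\otimes I_\Om$. By (D2) applied to
$I_\Om/J$, the zero map $\D_H\otimes J\to\D_H\otimes I_\Om$ is injective. So
$J$ has no non-zero map to a $\D_H$-vector space. It therefore lies in every
$I^k$, and is zero.
\end{proof}

Given an affine $\G$-set $\Om$, we write $I=I_\Om$ and
$V=\D\otimes_{\Q\G}I$. Extending the translations from $I$ to $V$ gives an
affine $\G$-space $\A=\Om+V$ containing $\Om$. By (D1), it is unchanged on
passing to a subgroup of finite index. The same construction shows that a
non-empty $\G$-set $\Om$ is affine whenever $I_\Om$ embeds in a $\D$-vector
space.

Let $\bar\Om=\Om\cup\{p(g):g\ne1\}\subset\A$. As $\D\otimes\Q[\G/H]=0$ for
$H\ne1$, the map $V\to\D\otimes I_{\bar\Om}$ is onto. It has a left inverse, so
it is an isomorphism. Hence, by Lemma \ref{affine},
\begin{equation}\label{independent}
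\text{the natural map } I_{\bar\Om}\to V\text{ is injective.}
\end{equation}

\begin{lemma}\label{tree}
Let $\Om$ be an affine $H$-set and $Y$ a non-empty invariant subset such that
$H$ acts freely on $\Om\smallsetminus Y$. If the inclusion $I_Y\to I_\Om$
factors through a projective $\Q H$-module, then there is an $H$-invariant tree
with vertex set $Y$.
\end{lemma}

\begin{proof}
Factor the inclusion as
$I_Y\overset{\iota}\to\Q E\overset{\eta}\to I_\Om$, with $E$ a free $H$-set,
and fix $y\in Y$. Since $H^1(H,\Q^E)=0$, there is $f\in\Q^E$ with
$hf-f=\iota(hy-y)$ for all $h$. Then $\mathcal V=f+\Q E$ is an $H$-stable
almost equality class of functions on $E$. The Almost Stability Theorem
\cite[III.8.5]{DD} says that such a class is the vertex set of an $H$-tree with
finite, and so here trivial, edge stabilisers.

We embed $Y$ equivariantly in $\mathcal V$ by $x\mapsto f+\iota(x-y)$. There is
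also an equivariant map $\mathcal V\to\Q\Om\smallsetminus\{0\}$, namely
$f+v\mapsto y+\eta(v)$. So if $h\ne1$ fixes a vertex, some non-trivial power of
$h$ fixes a point of $\Om$, which must lie in $Y$. As edge stabilisers are
trivial, that point is the given vertex. Thus $H$ acts freely on
$\mathcal V\smallsetminus Y$. At each vertex outside $Y$ choose, equivariantly,
an edge leading closer to $Y$, and contract these edges.
\end{proof}

\subsection{Good sets}
An affine $\G$-set $\Om$ is {\em good} if there is an exact sequence
$0\to P_1\to P_0\to I_\Om\to0$ with $P_0$ and $P_1$ free of finite rank, and
every subgroup isomorphic to $\Z^2$ fixes a point of $\Om$. It is then good for
every subgroup of finite index. The next proof is a relative form of an
argument in \cite{Fi}.

\begin{lemma}\label{fibre}
Let $\Om$ be good. After $\G$ is replaced by a subgroup of finite index, there
is an epimorphism $\phi:\G\to\Z$, with kernel $N$, such that $I$ is projective
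over $\Q N$. In particular there is an $N$-invariant tree $T$ with vertex set
$\Om$.
\end{lemma}

\begin{proof}
By Lemma \ref{affine} and duality, $\Ext^1_{\Q\G}(I,\D)=0$. For a complex of
finitely generated free modules over a finitely generated RFRS group, vanishing
of a cohomology group over $\D$ implies its vanishing over the Novikov rings of
a non-empty symmetric open set of characters of a subgroup of finite index
(\cite[Proposition 3.2]{Fi}, after \cite[Theorem 5.2]{Ki}). So we may assume
that $\Ext^1_{\Q\G}(I,-)$ vanishes on the Novikov rings of $\phi$ and $-\phi$,
for some epimorphism $\phi:\G\to\Z$. This functor is right exact and commutes
with direct sums, so it vanishes on all modules over either ring.

A module coinduced from $N$ consists of functions on $\G$. It is the sum of the
submodules of functions on whose support $\phi$ is bounded above, respectively
below, and these are modules over the two Novikov rings. By right exactness and
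Shapiro's lemma, $\Ext^1_{\Q N}(I,-)=0$. Lemma \ref{tree} provides $T$.
\end{proof}

In this situation we fix $t$ with $\phi(t)=1$. The skew Laurent polynomial ring
$\Lambda=\bigoplus_i\D_Nt^i$ is a principal ideal domain with division ring of
fractions $\D$. The $\Lambda$-module
$\D_N\otimes_{\Q N}I=\Lambda\otimes_{\Q\G}I$ is finitely generated. So its
image $M$ in $V$ is free of finite rank, and the kernel of the map to $V$,
being the torsion submodule, has finite dimension over $\D_N$.

\begin{lemma}\label{cyclic}
If $\Om$ is good, every point $p\in\A\smallsetminus\Om$ has cyclic stabiliser.
\end{lemma}

\begin{proof}
As $\G$ is torsion-free, we may pass to finite index and use Lemma \ref{fibre}.
For $H\le\G$, apply Lemma \ref{affine} to the middle term of
$$0\to I\to I_{\Om\cup Hp}\to\Q[H/H_p]\to0.$$
We find that $H_1(H_p;\D_H)$ embeds in the kernel of
$\D_H\otimes_{\Q H}I\to V$. Hence $b_1^{(2)}(\G_p)=0$ and
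$b_1^{(2)}(N_p)<\infty$. Now $\G_p$ acts freely on $\Om$, so $N_p$ acts freely
on $T$ and is free, of finite rank $k$. If $\G_p=N_p$ then $k\le1$. Otherwise
$\G_p=F_k\rtimes\Z$, and $k=0$ by \ref{ss:limit}(4) and goodness.
\end{proof}

\begin{lemma}\label{exists}
Let $\G$ be an iterated extension of centralisers and $C$ a maximal abelian
subgroup. There is a good $\G$-set with abelian stabilisers, one of which
is $C$.
\end{lemma}

\begin{proof}
Suppose first that we have some good set $\Om$ with abelian stabilisers. By
uniqueness of fixed points, $C$ fixes a point $p\in\A$. Its stabiliser is
abelian, by hypothesis or by Lemma \ref{cyclic}, so it equals $C$. If
$p\notin\Om$, then $C$ is cyclic and $\Q[\G/C]$ has a finite free resolution of
length 1. So $\Om\cup\G p$ is as required.

It remains to find $\Om$, which we do by induction. For a free group take
$\Om=\G$. Suppose that $\G^+=\G*_C(C\times\Z)$, and that $\Om$ is as in the
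statement for $\G$ and $C$. Form $\Om^+$ from $\G^+\times_\G\Om$ by collapsing
the orbit $\G^+/C$ to $\G^+/(C\times\Z)$. It is a union of copies of $\Om$,
joined at single points in the pattern of the Bass--Serre tree. Hence
$I_{\Om^+}=\Q\G^+\otimes_{\Q\G}I_\Om$. This module has a resolution of the
required kind, and by (D1) it embeds in $\D_{\G^+}\otimes_\D V$. The splitting
is acylindrical, so each $\Z^2$ is conjugate into a vertex group and fixes a
point of $\Om^+$.
\end{proof}

\subsection{Collapsing forests}

\begin{prop}\label{collapse}
Let $\Om$ be a good $\G$-set, $\Phi$ a finite set of pairs of points of $\Om$,
and $\epsilon>0$. There are a subgroup $\G'$ of finite index and a
$\G'$-invariant forest with vertex set $\Om$ such that:
\begin{enumerate}
\item the set $\Om'$ of components is a good $\G'$-set;
\item for each $(x,y)\in\Phi$, the points $gx$ and $gy$ lie in the same
component for all but a proportion $\epsilon$ of the cosets $\G'g$.
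\end{enumerate}
\end{prop}

\begin{proof}
Pass to the subgroup given by Lemma \ref{fibre}, replacing $\Phi$ by its
translates under coset representatives. Enlarge $\Phi$ so that the differences
$x-y$ generate $I$. An {\em edge} is an element $(g,(x,y))$ of $\G\times\Phi$.
It has ends $gx$ and $gy$, boundary $gx-gy$, and {\em height} $\phi(g)$.

Fix a $\Lambda$-basis $(e_j)$ of $M$; it is also a $\D$-basis of $V$. For
$J\subset\Z$, let $M_J$ be the $\D_N$-span of the $t^ie_j$ with $i\in J$, and
let $I_J$ be the $\Q$-span of the boundaries of the edges with height in $J$.
Choose an integer $C\geq1$ such that $I_{\{h\}}\subset M_{[h-C,h+C]}$ for all
$h$. As $I$ is finitely presented, we may also assume that the linear relations
among boundaries are spanned by relations whose heights differ by at most $C$.

\smallskip\noindent{\bf Step 1: walls.}
For $c\in\Z$, a {\em $c$-wall} is a component of the graph with vertex set
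$\Om$ and edges those of height in $[c,c+C]$. Let $\cW_c$ be the set of
$c$-walls; we regard these sets as disjoint. Thus $\Q\cW_c=\Q\Om/I_{[c,c+C]}$.
Two points of a $c$-wall differ by an element of $M^c:=M_{[c-C,c+2C]}$.

Put $I_c^-=I_{(-\infty,c+C]}$ and $I_c^+=I_{[c,\infty)}$. Their sum is $I$.
Their intersection is $I_{[c,c+C]}$, because each spanning relation lies in one
of the two ranges of heights. So we can define $\theta_c:I\to\Q\cW_c$ by
writing $u=u^-+u^+$, with $u^\pm\in I_c^\pm$, and taking the image of $u^-$.
Note that $g\theta_c(u)=\theta_{c+\phi(g)}(gu)$.

Let $\cP_c$ be the set of points $p(g)\notin\Om$, where $1\ne g\in N$ preserves
a $c$-wall $\alpha$. By (\ref{fixed}), such a point lies in $\alpha+M^c$. We
claim that
\begin{equation}\label{acyl}
\cP_0\cap\cP_1\cap\dots\cap\cP_\ell=\emptyset\quad\text{for some }\ell.
\end{equation}

Let $D=3C+1$ and $p\in\cP_0\cap\cP_D$. By Lemma \ref{cyclic}, a single
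non-trivial $g\in N_p$ preserves both a $0$-wall $\alpha$ and a $D$-wall
$\beta$. These walls determine $p$, since $M^0\cap M^D=0$. The element $g$ is
hyperbolic on $T$, and its axis lies in the convex hulls of both walls. So
there are an edge of $\alpha$ and an edge of $\beta$ such that the
$T$-geodesics joining their respective ends share an edge of $T$. There are
only finitely many $N$-orbits of such pairs, since $N$ acts freely on the edges
of $T$ and has finitely many orbits of edges of each height. Hence
$\cP_0\cap\cP_D$ consists of a finite number $\kappa$ of $N$-orbits.

Let $\ell=\kappa+D$, and suppose that $p$ lies in the intersection
(\ref{acyl}). The points $t^{-c}p$, $0\le c\le\kappa$, lie in
$\cP_0\cap\cP_D$, so two of them are in one $N$-orbit. Thus
$\G_p\not\subset N$, while $N_p\ne1$. This contradicts Lemma \ref{cyclic}.

\smallskip\noindent{\bf Step 2: the set $\Om'$.}
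For large $m$, let $\G'=\phi^{-1}(m\Z)$ and $B=[\ell+3C+1,\,m-2C-1]$. Put
$$W_0=\D_NI_B\subset M_{[\ell+2C+1,\,m-C-1]},\qquad W=\D_{\G'}W_0.$$
By (D1), any $\D_N$-basis of $M_{[0,m-1]}$ is a $\D_{\G'}$-basis of $V$. Using
one that extends a basis of $W_0$, we see that
$$W\cap M=\bigoplus_{k\in\Z}t^{km}W_0=W^-\oplus W^+,$$
where $W^-\subset M_{(-\infty,-C-1]}$ is the sum over $k<0$ and
$W^+\subset M_{[\ell+2C+1,\infty)}$ is the sum over $k\ge0$.

Let $\Om'$ be the image of $\Om$ in the affine $\G'$-space $\A/W$. The ends of
an edge with height in $B+m\Z$ lie in one fibre of $\Om\to\Om'$. So for large
$m$, (2) holds for any forest whose components are these fibres.

The kernel of $I\to I_{\Om'}$ is $K=\bigoplus_YI_Y$, where $Y$ runs over the
fibres. By Lemma \ref{affine} applied to $\Om'$, the space
$\D_{\G'}\otimes_{\Q\G'}K$ embeds in $V$. Its image is $W$, which is already
spanned by $I_{B+m\Z}\subset K$. Consequently
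\begin{equation}\label{dense}
K/I_{B+m\Z}\text{ has no non-zero map to a free $\Q\G'$-module.}
\end{equation}

\smallskip\noindent{\bf Step 3: if $u\in I_Y$, then the component of $u$ in
$W^-$ lies in $I_Y$.}
Fix $c\in[0,\ell]$. Let $Z$ be the $\G'$-set of pairs $(Y,\alpha)$, where $Y$
is a fibre and $\alpha$ is a $c'$-wall disjoint from $Y$, for some
$c'\equiv c\pmod m$. Define $\Theta:K\to\Q Z$ by sending $u\in I_Y$ to the sum
of the pairs $(Y,\alpha)$, each weighted by the coefficient of $\alpha$ in
$\theta_{c'}(u)$. If $u$ lies in $I_{c'}^-$ or in $I_{c'}^+$, then the
$c'$-walls contribute nothing. So the sum is finite, and the equivariant map
$\Theta$ vanishes on $I_{B+m\Z}$. By (\ref{dense}), its image involves no free
orbit of $Z$.

Now let $u\in I_Y$ and $y\in Y$, and write $\theta_c(u)=\sum a_\alpha\alpha$
with all $a_\alpha\ne0$. If $\alpha$ meets $Y$, choose
$p_\alpha\in\alpha\cap Y$. If not, we have just seen that some $g\ne1$
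stabilises $(Y,\alpha)$; then $g\in N$, and we put $p_\alpha=p(g)$. In both
cases, by (\ref{fixed}),
$$p_\alpha\in\Om\cup\cP_c,\qquad p_\alpha\in\alpha+M^c,\qquad
p_\alpha\in y+(W\cap M).$$
As $\sum a_\alpha=0$, the formal sum $\sum a_\alpha p_\alpha$ has an image $z$
in $W\cap M$, and $z\in u^-+M^c$. Hence $z\in M_{(-\infty,\ell+2C]}$ and
$u-z\in M_{[-C,\infty)}$. It follows that $z\in W^-$ and $u-z\in W^+$.

Thus $z$ is the component in question, and does not depend on $c$. By
(\ref{independent}), neither does the formal sum. By (\ref{acyl}), its support
lies in $\Om$, and so in $\Om\cap(y+W)=Y$.

\smallskip\noindent{\bf Step 4: the forest.}
By Step 3 and its translates under powers of $t^m$,
$$K=\bigoplus_kt^{km}(K\cap W_0)=\Q\G'\otimes_{\Q N}(K\cap W_0).$$
So the inclusion $K\to I$ factors through the projective module
$\Q\G'\otimes_{\Q N}I$. By (\ref{fixed}), the stabiliser of a fibre $Y$ acts
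freely on $\Om\smallsetminus Y$. Applying Lemma \ref{tree} to one fibre in each
orbit, we obtain a $\G'$-invariant forest whose components are the fibres.

The action on its edges is free, so $K$ is a free module, of finite rank
$\dim W$. Hence $I_{\Om'}=I/K$ has a resolution $P_1\oplus K\to P_0$ of the
required kind. The condition on $\Z^2$ passes from $\Om$ to $\Om'$, so $\Om'$
is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{treed}]
Let $\pi:\G\to Q$ be the epimorphism. By \ref{ss:limit}(3), $\ker\pi$ contains
a non-trivial element with cyclic centraliser $\<w\>$. Since $Q$ is
torsion-free, $w\in\ker\pi$. Embed $\G$ in an iterated extension of
centralisers $E$. By Lemma \ref{exists} there is a good $E$-set $\Om$ with
abelian stabilisers, one of which is the centraliser of $w$ in $E$.

Enumerate the pairs of points of $\Om$. Repeated use of Proposition
\ref{collapse} gives subgroups $E=E_0\ge E_1\ge\cdots$ of finite index and
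$E_j$-invariant forests on $\Om_{j-1}$ with sets of components $\Om_j$, where
$\Om_0=\Om$. At stage $j$ we take $\epsilon=1/j$, and we take $\Phi$ to consist
of the images of the first $j$ pairs and their translates by representatives of
$E_{j-1}\backslash E$. Edges have trivial stabilisers, so they can be lifted
equivariantly to $\Om$. We obtain forests $T_1\subset T_2\subset\cdots$ on
$\Om$, where $T_j$ is $E_j$-invariant and has the fibres of $\Om\to\Om_j$ as
its components.

Choose $(g_jE_j)$ in $\varprojlim E/E_j$ according to the invariant measure.
The increasing union $\bigcup g_jT_j$ is an $E$-invariant random forest. Each
of the first $j$ pairs is connected in it with probability at least $1-1/j$, so
it is almost surely a tree.

Now restrict to $\G$. Write $\Om=\coprod_i\G/C_i$, with $C_0=\<w\>$, and lift
the edges of the tree by a fixed equivariant rule to $\coprod_i\G\times\{i\}$.
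On each coset of $C_0$ add the edges $\{g,gw\}$. On the cosets of the other
$C_i$ add independent invariant random trees, which exist by
\ref{ss:treeings}(1). This gives an invariant random tree on a free $\G$-set.
Contract it onto $\G\times\{0\}$ as in Lemma \ref{tree}. The result is an
invariant random tree on $\G$ that contains all the edges $\{g,gw\}$.

Take the product of its law with a Bernoulli shift, and pass to an ergodic
component. This is a free action with a treeing that has $w$ as a member. By
\ref{ss:treeings}(2), its cost is $1-\chi(\G)>1$.
\end{proof}

\section{Couplings over a common quotient}\label{s:free}

\begin{proof}[Proof of Theorem \ref{coupled}]
Let $R$ be the orbit relation of the given action on $X$. We regard $\pi$ as a
cocycle on $R$, by $\pi(\gamma x,x)=\pi(\gamma)$. The treeing consists of $w$
and a family $\mathcal T$ of cost $k$. By \ref{ss:treeings}(1), we may replace
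$w$ by a transformation $a$ with the same orbits such that $a^m$ and $a$ have
the same invariant sets.

Define a cocycle $R\to\Z/m$ by giving $a$ the value 1 and $\mathcal T$ the
value 0, and let $R_m$ be its kernel. By Schreier's method, $R_m$ is treed by
$a^m$ and the families $a^{-j}\mathcal Ta^j$, $0\le j<m$. Let $R_0$ be the
relation generated by $a^m$ and $\mathcal T$. Since $\pi$ is trivial along $a$,
the skew products of $R_0$ and $R$ on $X\times Q$ have the same invariant sets.
In particular $R_0$ is ergodic.

We claim that for each $\sigma\in[R]$ there is $\theta\in[R_0]$ with
$\pi(\theta x,x)=\pi(\sigma x,x)$ for all $x$. Indeed, let $A_q$ be the set
where the right side equals $q$. The sets $A_q\times\{1\}$ and
$\sigma A_q\times\{q\}$ meet each invariant subset of $X\times Q$ in equal
measure. Hopf's principle, for the skew product of $R_0$, therefore provides
$\theta:A_q\to\sigma A_q$.

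Put $l=(m-1)k\ge r$, and $q_j=1$ for $j>r$. As $R_0$ is ergodic, we can slide
the families $a^{-j}\mathcal Ta^j$, $0<j<m$, along $R_0$ so that they assemble
into elements $\varphi_1,\dots,\varphi_l$ of $[R_m]$. Choose $\gamma_j\in\G$
with $\pi(\gamma_j)=q_j$, and apply the claim to $\gamma_j\varphi_j^{-1}$ to
obtain $\theta_j$. Slide $\varphi_j$ to $b_j=\theta_j\varphi_j$. Then
$\pi(b_jx,x)=q_j$ for all $x$.

By Hjorth's theorem, $R_0$ is treed by elements $c_0,\dots,c_k$ of $[R_0]$. The
$q_j$ generate $Q$, so we can slide the terminal point of each edge $(x,c_ix)$
along the $b_j$ until $\pi$ is trivial on that edge. The new edges form a
treeing of a relation $R_1$ on which $\pi$ is trivial. Each point emits $k+1$
of them, so every ergodic component of $R_1$ has cost $k+1$. By
\ref{ss:treeings}(3), $R_1$ is generated by a free action of $F_{k+1}$.

Together with the $b_j$, this gives a free action of $F=F_{l+k+1}=F_{mk+1}$
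that generates $R_m$, and $\pi(fx,x)$ is the image of $f$ under the epimorphism
in the statement.

Let $\G$ act on $X\times\Z/m$ through the cocycle above. Its orbits meet
$X\times\{0\}$ in the $F$-orbits. The required coupling is the space of pairs
$(\gamma x,x)$ with $x\in X\times\{0\}$, where $\G$ acts on the first
coordinate and $F$ on the second, with $\psi(\gamma x,x)=\pi(\gamma)$.
\end{proof}

\begin{lemma}\label{change}
If $\pi_i:\G_i\to Q_i$ is coupled to $\pi_i':\G_i'\to Q_i$ for each $i$, then
the preimages in $\prod\G_i$ and $\prod\G_i'$ of any subgroup $Q<\prod Q_i$ are
measure equivalent.
\end{lemma}

\begin{proof}
Let $\psi:\prod\Sigma_i\to\prod Q_i$ be the product of the given maps. Both
preimages act on $\psi^{-1}(Q)$. The set $\psi^{-1}(1)$ contains a fundamental
domain for $\prod\G_i$, and this is a fundamental domain for the action of the
first preimage on $\psi^{-1}(Q)$. The same applies to the second.
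\end{proof}

\section{Completion of the classification}\label{s:complete}

It remains to pass between two lattices in the same Lie group. We use
Gaboriau's coupling of free products \cite{Ga05}, which requires the following
known fact.

\begin{lemma}\label{domain}
Let $A$ and $A'$ be lattices of equal covolume in a simply connected nilpotent
Lie group $H$. The left action of $A$ and the right action of $A'$ have a
common fundamental domain.
\end{lemma}

\begin{proof}
Let $D$ and $D'$ be bounded fundamental domains, and let $Y\subset H$ be
invariant under both actions. By polynomial growth, some sequence of balls is a
two-sided F\o lner sequence. The density of $Y$ in these balls tends both to
its density in $D$ and to its density in $D'$. By Hopf's principle there are
therefore partitions $D=\coprod D_j$ and $D'=\coprod a_jD_ja_j'$, with
$a_j\in A$ and $a_j'\in A'$. The set $\coprod a_jD_j$ is a fundamental domain
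for both actions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flexible}]
Use the isomorphism of Lie data to identify $G_i'$ with $G_i$ and $G'$ with
$G$. Choose $c_i>0$ so that $A_i=Q_i\times\Z$ and $A_i'=Q_i'\times c_i\Z$ have
equal covolume in $H_i=G_i\times\R$. Put $B_i=A_i*\<w\>$ and
$B_i'=A_i'*\<w\>$, with $w$ of infinite order, and map these groups to $A_i$
and $A_i'$ by killing $w$. Let $\hat S<\prod B_i$ and $\hat S'<\prod B_i'$ be
the preimages of $Q$ and $Q'$.

The map $B_i\to Q_i$ is 1-treed, by \ref{ss:treeings}(1). The map $\pi_i$ is
$k_i$-treed for some $k_i$, by Theorem \ref{treed}. By Theorem \ref{coupled},
for large $m$ both are coupled to the same epimorphism $F_{mk_i+1}\to Q_i$. Two
applications of Lemma \ref{change} show that $S$ is measure equivalent to
$\hat S$. Likewise $S'$ is measure equivalent to $\hat S'$.

Let $X_i\subset H_i$ be given by Lemma \ref{domain}. Put
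$\Sigma_i=X_i\times B_i'$, with $B_i'$ acting by right multiplication. Define a
left action of $B_i$ by
$$w(x,b)=(x,wb),\qquad a(x,b)=(x',a'b),$$
where $a\in A_i$ and $ax=x'a'$ with $x'\in X_i$ and $a'\in A_i'$. For each $x$,
the assignment $a\mapsto a'$ is a bijection $A_i\to A_i'$ that preserves the
identity. By the normal form theorem for free products, $X_i\times\{1\}$ is a
fundamental domain for a free action of $B_i$, as it is for $B_i'$.

Let $\psi_i(x,b)\in H_i$ be the product of $x$ and the image of $b$ in $A_i'$.
The map $\psi_i$ is equivariant on both sides. Each of its fibres is a single
free orbit of $\ker(B_i\to A_i)$, and also of $\ker(B_i'\to A_i')$.

Let $\Sigma\subset\prod\Sigma_i$ be the preimage of
$H=G\times\R^n<\prod H_i$. Give it the measure obtained by integrating counting
measure on the fibres against Haar measure on $H$. Since $H$ maps onto each
$H_i$, null sets in $H_i$ have null preimages. The group $H$ is unimodular, so
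$\hat S$ and $\hat S'$ preserve this measure. The image of $\hat S$ in $H$ is
the lattice $Q\times\Z^n$, and the kernel acts simply transitively on each
fibre. So $\hat S$ acts freely, with a fundamental domain of finite measure.
The same holds for $\hat S'$, and $\Sigma$ is a coupling.
\end{proof}

By Proposition \ref{reduce}, Theorem \ref{main} is now proved.

\section{From Theorem \ref{main} to the corollaries}

\begin{proof}[Proof of Corollary \ref{c:products}]
Products of free groups have $\q=0$, and they realise every $n$, with or
without centre. So by Theorem \ref{main} the first condition says that $\q=0$.
This holds exactly when the group is virtually a direct product of limit
groups. By \cite[Corollary 1.1]{BHMS1} and \ref{ss:limit}(1), that is
equivalent to being of type $\FP_\infty(\Q)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:finiteness}]
It is enough to read these properties off from the Lie datum of a standard
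group $S$ with $d=0$. We may assume that $2\le k\le n$, since type $\FP_n(\Q)$
implies type ${\rm F}_\infty$ by \cite[Theorem A]{BHMS1}. If $S$ is of type
$\FP_k(\Q)$, then its image in the product of any $k$ factors has finite index
\cite{Ko}. This condition in turn implies type ${\rm F}_k$
\cite[Theorem 1.3]{CS}. So either property holds exactly when $\q$ maps onto
the sum of any $k$ of the $\q_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:nilpotent}]
Let $\mathfrak n$ be the real Lie algebra of $N$, of class $c$, and put
$n=c+2$. We use the Hall--Petresco construction. Let
$\q\subset\mathfrak n^n$ consist of the tuples $(f(1),\dots,f(n))$, where
$$f(t)=x_0+tx_1+\dots+t^cx_c,\qquad x_0\in\mathfrak n,\quad
x_j\in\gamma_j(\mathfrak n)\ \text{ for } j\ge1.$$
This is a rational subalgebra. It maps onto each pair of summands, by linear
interpolation. It meets each summand trivially, since a non-zero $f$ has at
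most $c$ zeros.

Choose a lattice $Q$ in the corresponding Lie group, and let $Q_i$ be its
projections. Choose epimorphisms onto the $Q_i$ from non-abelian free groups of
finite rank. The resulting standard group $S_N$, with $d=0$, is finitely
presented by \cite[Theorem A]{BHMS2}. Its Lie datum determines $\mathfrak n$
and is determined by it, so Theorem \ref{main} applies.
\end{proof}

\end{document}
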